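\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,bm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Aa}{\mathbb{A}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\mld}{\operatorname{mld}}
\newcommand{\MLD}{\operatorname{MLD}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\fr}[1]{\langle #1\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

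\begin{document}

\title[The ACC for mlds and the index conjecture]{On the equivalence of the ACC for minimal log discrepancies and Shokurov's index conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Shokurov's ACC conjecture for minimal log discrepancies and his index conjecture for klt pairs, each taken in all dimensions, are equivalent in the interval $(0,1]$. The equivalence holds one value at a time. The resulting bound on the index extends to log Calabi--Yau fibrations of Fano type and has a version for real coefficients. In particular, the ACC for canonical thresholds implies that the Gorenstein index of a klt singularity with minimal log discrepancy $a\le 1$ is bounded in terms of $a$ and the dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

All varieties are quasi-projective and defined over $\Cc$.

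This paper compares two invariants of a singularity: its \emph{minimal log discrepancy} and its \emph{index}.

\begin{defn}[Minimal log discrepancies]
The \emph{minimal log discrepancy} (mld) of an lc pair $(X,B)$ at a not necessarily closed point $x$ is
$$\mld(x,X,B):=\min\{a(E,X,B)\mid E\text{ is a prime divisor over $X$ with center }\bar x\}.$$
\end{defn}

\begin{defn}[Indices]
The \emph{index} at $x$ of a $\Qq$-Cartier $\Qq$-divisor $D$ is the least integer $r>0$ such that $rD$ is Cartier near $x$.
\end{defn}

\noindent\textbf{Minimal log discrepancies}. Shokurov \cite{Sho04} reduced the termination of flips to two properties of mlds. The first is lower semicontinuity, for which a proof was recently posted by Landi \cite{Lan26}. The second is the ascending chain condition (ACC).

\begin{conj}[{\cite{Sho88}}, ACC for mlds]\label{conj:acc}
For every integer $d>0$ and every set $\Ii\subset[0,1]$ satisfying the descending chain condition (DCC), the set $\MLD(d,\Ii)$ of all mlds of $d$-dimensional lc pairs with coefficients in $\Ii$ satisfies the ACC.
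\end{conj}

Known cases include surfaces \cite{Ale93}, toric pairs \cite{Bor97,Amb06}, exceptional singularities \cite{HLS19} and terminal threefolds \cite{HLL22}. Birkar and Shokurov \cite{BS10} deduced from Conjecture \ref{conj:acc} the ACC for $a$-lc thresholds. Liu \cite{Liu18} proved the converse in the interval $[0,1)$, in each fixed dimension.\vspace{2mm}

\noindent\textbf{Indices}. A second conjecture of Shokurov says that the mld controls the index. We use its form for pairs (cf.\ \cite{Kaw15,CH21}).

\begin{conj}[Index conjecture]\label{conj:index}
Let $d>0$ be an integer, $a>0$ a rational number and $\Ii\subset[0,1]\cap\Qq$ a DCC set. There is an integer $I>0$ such that, whenever $(X,B)$ is a $d$-dimensional klt pair with coefficients in $\Ii$ and $x\in X$ is a closed point with $\mld(x,X,B)=a$, the divisor $I(K_X+B)$ is Cartier near $x$.
\end{conj}

This is known for surfaces \cite{CH21} and, when $B=0$, for toric singularities \cite{Amb09} and canonical threefolds \cite{Kaw15}; see also \cite{HLL22}. Nakamura and Shibata \cite{NS26} showed that it fails if klt is weakened to lc.

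Both conjectures would follow from Shokurov's conjecture on bounded $\epsilon$-lc complements (see \cite{CH21}), but they are statements of different kinds:
\begin{itemize}
\item Conjecture \ref{conj:acc} concerns sequences whose mlds increase. In Conjecture \ref{conj:index} the mld is constant.
\item The mld is the log discrepancy of a single divisor. A bound on the index bounds the denominators of the log discrepancies of all divisors.
\end{itemize}

\begin{ques}\label{ques}
Does Conjecture \ref{conj:acc} imply Conjecture \ref{conj:index}?
\end{ques}

Our main theorem answers Question \ref{ques} positively for all $a\le1$, that is, for every klt singularity that is the center of a divisor of non-positive discrepancy.

\begin{thm}\label{thm:main}
Let $0<a\le1$ be a rational number. The following statements, each taken for all dimensions and all DCC sets of coefficients, are equivalent:
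\begin{enumerate}
\item $a$ is not an accumulation point from below of $\MLD(d,\Ii)$.
\item The $a$-lc thresholds satisfy the ACC.
\item Conjecture \ref{conj:index} holds for the value $a$.
\end{enumerate}
\end{thm}

The substance of the theorem is that (1) implies (3); the other implications are elementary or known. We prove this implication for real coefficients and for \emph{Calabi--Yau germs}, that is, germs of klt log Calabi--Yau fibrations of Fano type (Definition \ref{defn:germ}). Singularities are the case $X=Z$.

\begin{thm}\label{thm:forward}
Let $0<a\le1$ be a real number which is not an accumulation point from below of $\MLD(d',\Ii')$ for any $d'$ and any DCC set $\Ii'\subset[0,1]$. Let $d>0$ be an integer and $\Ii\subset[0,1]$ a DCC set. Then there are real numbers $\mu_1,\dots,\mu_s$, depending only on $d$, $\Ii$ and $a$, with the following property. Assume that
\begin{itemize}
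\item $(X/Z\ni z,B)$ is a Calabi--Yau germ of dimension $d$,
\item the coefficients of $B$ belong to $\Ii$, and
\item $\mld(X/Z\ni z,B)=a$.
\end{itemize}
Then $K_X+B=\sum_j\mu_jP_j$ over a neighborhood of $z$, where the $P_j$ are principal divisors. If $\Ii\subset\Qq$, then one may take $s=1$ and $\mu_1=1/I$ for an integer $I>0$.
\end{thm}

\begin{cor}\label{cor:main}
The following statements, each taken in all dimensions, are equivalent:
\begin{enumerate}
\item Conjecture \ref{conj:acc} holds for mlds in $[0,1]$.
\item Canonical (that is, $1$-lc) thresholds satisfy the ACC.
\item Conjecture \ref{conj:index} holds for every rational number $0<a\le 1$.
\end{enumerate}
\end{cor}

We prove neither conjecture. Unlike the equivalence in \cite{Liu18}, ours does not preserve the dimension. For $a>1$ we obtain the conclusion of Theorem \ref{thm:forward} only from a version of Conjecture \ref{conj:acc} that allows one negative coefficient (Theorem \ref{thm:general} and Remark \ref{rem:above1}).

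One ingredient is unconditional. It says that the index can be read off, up to a bounded factor, from the lc places of a single complement.

\begin{thm}\label{thm:places}
Let $d>0$ be an integer and $\epsilon>0$ a real number. There is an integer $r_0=r_0(d,\epsilon)$ with the following property. Assume that
\begin{itemize}
\item $(X/Z\ni z,B)$ is an $\epsilon$-lc Calabi--Yau germ of dimension $d$,
\item $B^+$ is an $\Rr$-complement of it which has an lc place over $z$ and no log discrepancy in $(0,\epsilon)$, and
\item $D\sim_{\Qq}0$ is a Weil divisor on $X$ such that $\mult_ED\in\Zz$ for every lc place $E$ of $(X,B^+)$.
\end{itemize}
Then $rD\sim0$ over a neighborhood of $z$ for some integer $0<r\le r_0$.
\end{thm}

Theorem \ref{thm:places} rests on the Cartier divisor conjecture of Birkar and Shokurov, proved in the recent preprint \cite{OAI26}.

Given Theorem \ref{thm:places}, we must bound the denominators of $a(E,X,B)$, where $E$ runs over the lc places of a bounded complement. We use the ACC twice, in opposite directions. First, because the mld is exactly $a$, these log discrepancies satisfy the DCC. Second, for each Weil divisor $D$, consider the least of them among those $E$ for which $\mult_ED$ is not an integer. These minima satisfy the ACC. So they form a finite set, and this bounds all the denominators at once.

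Both steps take place on Seifert bundles over $X$ or over a model of $X$. These bundles, and the description of their invariant valuations, are standard (cf.\ \cite{Kol04,AH06}). For a cyclic quotient singularity, passing to such a bundle is the familiar operation of adjoining a coordinate of prescribed weight. The device of extracting a divisor and adjusting its coefficient is also standard; see \cite{BS10,HMX14,Liu18}. Here the coefficient may be negative, and the bundle is what allows us to apply the ACC to it.

\vspace{2mm}
\noindent\textit{Structure of the paper}. Section 2 fixes notation. Section 3 computes mlds on Seifert bundles and extends the ACC to a negative coefficient. Section 4 constructs the complements we need and proves Theorem \ref{thm:places}. Section 5 proves the two chain conditions. Section 6 completes the proofs.

\section{Notation and conventions}

Our terminology follows \cite{KM98,Bir19}. We write $a(E,X,B)$ for the log discrepancy, and $B\in\Ii$ if the nonzero coefficients of $B$ lie in $\Ii$. A \emph{sub-pair} is defined like a pair, except that $B$ need not be effective. Weil divisors have integer coefficients. An \emph{lc place} is a prime divisor over $X$ (possibly on $X$) of log discrepancy $0$.

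\begin{defn}[Valuations]
A \emph{valuation} of $X$ means $v=m\cdot\ord_E$, where $E$ is a prime divisor over $X$ and $m\ge0$ is an integer. It is \emph{trivial} if $m=0$. We set $a(v,X,B):=m\cdot a(E,X,B)$, and $v(D):=m\cdot\mult_ED$ for an $\Rr$-Cartier $\Rr$-divisor $D$.

For $t\in\Rr$, let $\fr{t}$ be the unique element of $(0,1]$ congruent to $t$ modulo $\Zz$. Thus
\begin{equation}\label{eq:saw}
\fr{t}+\fr{-t}=\begin{cases}1&\text{if }t\notin\Zz,\\2&\text{if }t\in\Zz.\end{cases}
\end{equation}
\end{defn}

\begin{defn}[Calabi--Yau germs]\label{defn:germ}
A \emph{Calabi--Yau germ} $(X/Z\ni z,B)$ consists of a contraction $X\to Z$ with $\dim Z>0$, a closed point $z\in Z$ and a klt pair $(X,B)$, such that $X$ is of Fano type over $Z$ and $K_X+B\sim_{\Rr,Z}0$. Its dimension is $\dim X$. We shrink $Z$ around $z$ freely. In particular we assume that $Z$ is affine and $K_X+B\sim_{\Rr}0$.

A prime divisor $E$ over $X$ is \emph{over $z$} if its image in $Z$ is $z$, \emph{passes through $z$} if its image contains $z$, and is \emph{vertical} if its image is not $Z$. We set
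$$\mld(X/Z\ni z,B):=\min\{a(E,X,B)\mid E\text{ is over }z\}.$$
Let $\mathcal C(d,\Ii,a)$ be the class of Calabi--Yau germs of dimension $d$ with $B\in\Ii$ and $\mld(X/Z\ni z,B)=a$.

An \emph{$\Rr$-complement} of the germ is an $\Rr$-divisor $B^+\ge B$ such that, after shrinking $Z$, the pair $(X,B^+)$ is lc and $K_X+B^+\sim_{\Rr}0$.
\end{defn}

\begin{rem}\label{rem:shrink}
Let $B^+$ be an $\Rr$-complement.

(1) The effective divisors $\sim_\Rr0$ supported on $\Supp(B^+-B)$ form a rational polyhedral cone. Hence
$$B^+-B=\sum_k g_k\ddiv(\varphi_k),\qquad g_k>0,\quad \varphi_k\in\Oo(X)=\Oo(Z).$$
In particular every lc place of $(X,B^+)$ is vertical.

(2) Fix a log resolution of $(X,B^+)$, and remove from $Z$ the images of those strata of the snc divisor whose images miss $z$. Then every lc place of $(X,B^+)$ passes through $z$. Moreover, if $\epsilon\le1$ and $a(E,X,B)\ge\epsilon$ for all $E$ passing through $z$, then $(X,B)$ is $\epsilon$-lc.
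\end{rem}

\begin{defn}\label{defn:statements}
Let $a>0$ be a real number. We consider three statements, each of which is required for every dimension $d$ and every DCC set $\Ii\subset[0,1]$.
\begin{itemize}
\item $\bm M(a)$: the number $a$ is not the limit of a strictly increasing sequence in $\MLD(d,\Ii)$.
\item $\bm S(a)$: for every ACC set $\mathcal K\subset[0,+\infty)$, the number $a$ is not the limit of a strictly increasing sequence of numbers
$$\mld(y,Y,\Delta-kS).$$
Here $\dim Y=d$, $\Delta\in\Ii$, $k\in\mathcal K$, $S$ is zero or a $\Qq$-Cartier prime divisor containing $y$, and $(Y,\Delta+S)$ is lc.
\item $\bm L(a)$: for every DCC set $\Ii'\subset[0,+\infty)$, the $a$-lc thresholds
$$\sup\{t\ge0\mid (X,B+tG)\text{ is lc near $x$ and }\mld(x,X,B+tG)\ge a\}$$
satisfy the ACC. Here $\dim X=d$, $B\in\Ii$, $(X,B)$ is lc with $\mld(x,X,B)\ge a$, and $G\in\Ii'$ is $\Rr$-Cartier.
\end{itemize}
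Taking $S=0$ shows that $\bm S(a)$ implies $\bm M(a)$.
\end{defn}

\section{Seifert bundles}

\begin{defn}
Let $D_1,\dots,D_s$ be $\Qq$-Cartier Weil divisors on a normal variety $X$. For $m\in\Zz_{\ge0}^s$ write $D_m:=\sum m_jD_j$. The associated \emph{Seifert bundle} is
$$\pi:W:=\Spec_X\bigoplus_{m\in\Zz_{\ge0}^s}\Oo_X(-D_m)\,t^m\longrightarrow X.$$
\end{defn}

The variety $W$ is normal, has function field $\Cc(X)(t_1,\dots,t_s)$ and carries an action of $\mathbb G_m^s$. Locally over $X$ it is finite over $X\times\Aa^s$, so $\pi$ is equidimensional. Over the smooth locus of $X$ it is a direct sum of line bundles. Let $H_1,\dots,H_s$ be the closures of the coordinate hyperplanes. Using the form $\omega\wedge\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_s}{t_s}$, where $\omega$ is a rational top form on $X$, we get
\begin{equation}\label{eq:can}
\ddiv(t_j)=H_j-\pi^*D_j,\qquad K_W+\sum H_j=\pi^*K_X.
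\end{equation}
In particular each $H_j$ is $\Qq$-Cartier. We identify $X$ with the zero section of $W$.

\begin{lem}\label{lem:val}
Let $(X,B)$ be a pair, $c_1,\dots,c_s\in[0,1]$, and $B_W:=\pi^*B+\sum(1-c_j)H_j$. The $\mathbb G_m^s$-invariant valuations of $W$ correspond bijectively to the pairs $(v,w)$, where $v$ is a valuation of $X$ and $w\in\Qq_{\ge0}^s$ satisfies $w_j\equiv v(D_j)\bmod\Zz$ for all $j$. The valuation $\tilde v$ given by $(v,w)$ satisfies:
\begin{enumerate}
\item $\tilde v(\psi t^m)=v(\ddiv(\psi)-D_m)+\sum m_jw_j$ for $\psi\in\Cc(X)^*$;
\item its center lies in the zero section if and only if every $w_j>0$, and it is then the center of $v$;
\item $a(\tilde v,W,B_W)=a(v,X,B)+\sum c_jw_j$.
\end{enumerate}
\end{lem}

\begin{proof}
An invariant divisorial valuation of $\Cc(X)(t_1,\dots,t_s)$ has the form
$$\tilde v\Big(\sum\psi_mt^m\Big)=\min_m\Big(v(\psi_m)+\sum m_jn_j\Big),$$
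where $v$ is its restriction to $\Cc(X)$ and $n_j=\tilde v(t_j)\in\Zz$. Conversely, let $v$ be a multiple of $\ord_E$ with $E$ on a smooth model $Y$, and let $n\in\Zz^s$. Then this formula defines a monomial valuation on $Y\times(\mathbb P^1)^s$, with respect to the pullbacks of $E$ and of the toric boundary.

Put $w_j:=n_j+v(D_j)$, which equals $\tilde v(H_j)$ by \eqref{eq:can}. This gives (1). For a local section $\psi$ of $\Oo_X(-D_m)$, the first term in (1) is non-negative, and it is zero when $D_m$ is Cartier and $\psi$ is a generator. So $\tilde v$ has a center on $W$ exactly when all $w_j\ge0$, and (2) follows as well. The monomial description and \eqref{eq:can} give $a(\tilde v,W,\pi^*B+\sum H_j)=a(v,X,B)$, which proves (3).
\end{proof}

\begin{lem}\label{lem:mld}
In Lemma \ref{lem:val}, suppose that $(X,B)$ is lc and let $x\in X$ be a point of positive codimension. Then $(W,B_W)$ is lc and
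$$\mld(x,W,B_W)=\min_v\Big(a(v,X,B)+\sum_jc_j\fr{v(D_j)}\Big),$$
where $v$ runs over the valuations of $X$ with center $\bar x$.
\end{lem}

\begin{proof}
Take an equivariant log resolution of $(W,B_W)$ and of the ideal of $\bar x$. It shows that log canonicity can be tested, and the mld computed, on invariant divisors. Now apply Lemma \ref{lem:val}: the least positive value allowed for $w_j$ is $\fr{v(D_j)}$.
\end{proof}

\begin{prop}\label{prop:twisted}
Assume $\bm M(a)$. Fix integers $d>0$, $s\ge0$ and a DCC set $\Ii\subset[0,1]$. For each $i\ge1$, assume that
\begin{itemize}
\item $(X_i,B_i)$ is lc of dimension $d$, $B_i\in\Ii$, and $x_i\in X_i$ is a point of positive codimension,
\item $D_{i,1},\dots,D_{i,s}$ are $\Qq$-Cartier Weil divisors on $X_i$, and
\item $c_{i,1},\dots,c_{i,s}$ are real numbers with $c_{i,j}\ge c_{i+1,j}\ge0$.
\end{itemize}
Then the numbers
$$\alpha_i:=\min_{v\text{ with center }\bar x_i}\Big(a(v,X_i,B_i)+\sum_jc_{i,j}\fr{v(D_{i,j})}\Big)$$
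cannot form a strictly increasing sequence in $[0,a]$. In particular $\MLD(d,\Ii)\cap[0,a]$ satisfies the ACC.
\end{prop}

\begin{proof}
Suppose that $\alpha_i$ strictly increases to $b\le a$. Adding the zero divisor with weight $a-b$, we may assume $b=a$. Repeating each divisor a fixed number of times and dividing its weight accordingly, we may assume that all weights are at most $1$. By Lemma \ref{lem:mld}, the $\alpha_i$ are then mlds of lc pairs of a fixed dimension with coefficients in the DCC set $\Ii\cup\{1-c_{i,j}\}_{i,j}$. This contradicts $\bm M(a)$.
\end{proof}

\begin{thm}\label{thm:sub}
If $0<a\le1$, then $\bm M(a)$ implies $\bm S(a)$.
\end{thm}

\begin{proof}
Let $y,Y,\Delta,S,k$ be as in Definition \ref{defn:statements}. The case $S=0$ is $\bm M(a)$, so assume $S\ne0$. For a valuation $v$ with center $\bar y$ we have $v(S)>0$. Compare the two numbers
$$a(v,Y,\Delta-kS)=a(v,Y,\Delta)+k\,v(S)\qquad\text{and}\qquad a(v,Y,\Delta)+k\fr{v(S)}.$$
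If $v(S)\le1$, they are equal. If $v(S)>1$, both exceed $1$, because log canonicity of $(Y,\Delta+S)$ gives $a(v,Y,\Delta)\ge v(S)$. Hence, whenever $\mld(y,Y,\Delta-kS)\le1$,
$$\mld(y,Y,\Delta-kS)=\min_v\big(a(v,Y,\Delta)+k\fr{v(S)}\big).$$
Every sequence in $\mathcal K$ has a non-increasing subsequence, so Proposition \ref{prop:twisted} applies.
\end{proof}

\section{Complements}

We use the following theorem of Han, Liu and Shokurov. It extends Birkar's boundedness of complements \cite{Bir19}; a local version for finite sets of coefficients is \cite[Lemma 4.3]{Liu18}.

\begin{thm}[{\cite[Theorem 1.10]{HLS19}}]\label{thm:hls}
Let $d>0$ be an integer and $\Ii\subset[0,1]$ a DCC set. There are an integer $n>0$ and a finite set $\Ii_0\subset(0,1]$ with the following property. Let $Y\to Z$ be a contraction of Fano type with $\dim Y=d$, let $z\in Z$, and let $(Y,\Delta)$ be a pair with $\Delta\in\Ii$. Suppose that, over a neighborhood of $z$, there is $\Delta'\ge\Delta$ with $(Y,\Delta')$ lc and $K_Y+\Delta'\sim_\Rr0$. Then, over a neighborhood of $z$, there is
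$$\Delta^+=\sum a_j\Delta_j\ge\Delta,\qquad a_j\in\Ii_0,\quad\sum a_j=1,$$
such that each $(Y,\Delta_j)$ is lc and $n(K_Y+\Delta_j)\sim0$.
\end{thm}

\begin{lem}\label{lem:extract}
Let $B^+$ be an $\Rr$-complement of a Calabi--Yau germ $(X/Z\ni z,B)$; we allow $B^+=B$. Let $E$ be a prime divisor over $X$ with $a(E,X,B^+)<1$. Then there is a $\Qq$-factorial variety $Y$, birational to $X$ over $Z$ and of Fano type over $Z$, such that
\begin{enumerate}
\item $E$ is a divisor on $Y$, and every other prime divisor on $Y$ is a divisor on $X$;
\item if $E$ is vertical and passes through $z$, then $E$ contains the fiber of $Y$ over $z$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a klt pair $(X,\Theta)$ with $-(K_X+\Theta)$ ample over $Z$. For small $\eta>0$, the boundary $(1-\eta)B^++\eta\Theta$ has the same two properties, and $E$ has log discrepancy $<1$ for it. By \cite[Corollary 1.4.3]{BCHM10} there is a projective birational morphism $Y\to X$, with $Y$ $\Qq$-factorial, that satisfies (1). The crepant pullback of this boundary is effective, so $Y$ is of Fano type over $Z$.

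Suppose that $E$ is vertical. Then $-E$ is pseudo-effective over $Z$, so a $(-E)$-MMP over $Z$ ends with a model on which $-E$ is nef over $Z$ \cite{BCHM10}. This MMP does not contract $E$, since a divisor is negative on the extremal ray that contracts it. Replace $Y$ by the resulting model. The fiber over $z$ is connected. If it met $E$ without being contained in $E$, it would contain a curve $C$ with $E\cdot C>0$. This proves (2).
\end{proof}

Since $K_X+B\sim_\Rr0$, there is a sub-pair $(Y,B_Y)$ with $K_Y+B_Y\sim_\Rr0$ and with the same log discrepancies as $(X,B)$. By (1),
\begin{equation}\label{eq:BY}
B_Y=\Delta+(1-a(E,X,B))E,
\end{equation}
where $\Delta\ge0$ does not contain $E$ and each coefficient of $\Delta$ is a coefficient of $B$. The same construction applies to $B^+$. If $E$ is an lc place of $(X,B^+)$, then $B_Y^+\ge\Delta+E$, and so $(Y,\Delta+E)$ is lc.

\begin{lem}\label{lem:comp}
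Let $d>0$ be an integer and $\Ii\subset[0,1]$ a DCC set. There are a finite set $\Ii^+\subset[0,1]$ and a real number $0<\gamma\le1$ such that every Calabi--Yau germ $(X/Z\ni z,B)$ of dimension $d$ with $B\in\Ii$ has an $\Rr$-complement $B^+$ satisfying:
\begin{enumerate}
\item $B^+\in\Ii^+$;
\item $(X,B^+)$ has no log discrepancy in $(0,\gamma)$;
\item $(X,B^+)$ has an lc place over $z$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $c$ be the lc threshold of $\mathfrak m_z\Oo_X$ with respect to $(X,B)$. Add to $B$ the divisors of $N\gg0$ general elements of $\mathfrak m_z$, each with coefficient $c/N$. This gives an $\Rr$-complement with an lc place $E$ over $z$. Let $Y\to X$ be the morphism constructed in the first paragraph of the proof of Lemma \ref{lem:extract}, and let $\Delta$ be as in \eqref{eq:BY}.

Apply Theorem \ref{thm:hls} to $(Y,\Delta+E)$, and let $B^+=\sum a_jB_j$ be the pushforward of the result to $X$. Then $B^+\ge B$, each $(X,B_j)$ is lc with $n(K_X+B_j)\sim0$, and $E$ is an lc place of $(X,B^+)$. The coefficients and log discrepancies of each $(X,B_j)$ lie in $\frac1n\Zz_{\ge0}$. This gives (1), and (2) with $\gamma=\frac1n\min\Ii_0$.
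\end{proof}

The other external input is the Cartier divisor conjecture of Birkar and Shokurov.

\begin{thm}[{\cite{OAI26}}]\label{thm:bs}
Let $d>0$ be an integer and $\epsilon>0$ a real number. There is $\tau=\tau(d,\epsilon)>0$ with the following property. Let $g:W\to T$ be a contraction of Fano type with $\dim W=d$ and $\dim T>0$. Let $(W,\Gamma)$ be an $\epsilon$-lc pair with $-(K_W+\Gamma)$ nef over $T$, and let $o\in T$ be a closed point. Then, after shrinking $T$ around $o$, there is an effective Cartier divisor $P$ containing $o$ such that $(W,\Gamma+\tau g^*P)$ is lc.
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:places}]
We may assume $\epsilon\le\frac12$. Let $r$ be the least positive integer such that $rD\sim0$ over a neighborhood of $z$, and shrink $Z$ so that $rD=\ddiv(\psi_0)$. Let $E$ be an lc place of $(X,B^+)$ over $z$. We show that $r\le1/\tau(d+1,\epsilon)$.

\smallskip\noindent\textit{Step 1: a contraction of Fano type.}
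Let $\pi:W\to X$ be the Seifert bundle of $D$, with zero section $H$. The function $h:=\psi_0t^r$ has divisor $rH$ and makes $W$ finite over $X\times\Aa^1$. The Stein factorization of $W\to Z\times\Aa^1$ is a contraction
$$g:W\to T=\Spec R,\qquad R=\bigoplus_{j\ge0}H^0(X,\Oo_X(-jD))\,t^j.$$
Let $o\in T$ be the point with maximal ideal $\mathfrak n:=\mathfrak m_z\oplus R_{>0}$.

Choose a klt pair $(X,\Theta)$ with $-(K_X+\Theta)$ ample over $Z$. By Lemma \ref{lem:val}, $(W,\pi^*\Theta)$ is klt. By \eqref{eq:can}, $K_W+\pi^*\Theta\sim_\Rr\pi^*(K_X+\Theta)$, which is anti-ample over $T$. So $g$ is of Fano type.

\smallskip\noindent\textit{Step 2: an $\epsilon$-lc boundary.}
Write $B^+-B=\sum g_k\ddiv(\varphi_k)$ as in Remark \ref{rem:shrink}. Choose an integer $l\ge1$ with $l\ge\ord_E(\varphi_k)$ for all $k$. Consider the $\mathbb G_m$-invariant ideals $\mathfrak a_k:=(\varphi_k,h^l)\subset\Oo_W$. By Lemma \ref{lem:val}, the log discrepancy of $(W,\pi^*B,\prod\mathfrak a_k^{g_k})$ at a nontrivial invariant valuation $(v,w)$ is
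\begin{equation}\label{eq:A}
A(v,w)=a(v,X,B)+w-\sum_kg_k\min\{v(\varphi_k),\,lrw\}.
\end{equation}
We claim that $A(v,w)\ge\epsilon$. If $w=0$, then $v$ is nontrivial and $A(v,w)=a(v,X,B)\ge\epsilon$. Suppose $w>0$. We have
$$A(v,w)\ge a(v,X,B^+)+w.$$
If $a(v,X,B^+)>0$, then it is at least $\epsilon$ by hypothesis. Otherwise $v$ is trivial or a multiple of an lc place. Then $v(D)\in\Zz$, so $w\ge1$. This proves the claim.

An equivariant log resolution now shows that $(W,\pi^*B,\prod\mathfrak a_k^{g_k})$ is $\epsilon$-lc. For $N\gg0$ and each $k$, add to $\pi^*B$ the divisors of $N$ general linear combinations of $\varphi_k$ and $h^l$, each with coefficient $g_k/N$. Call the result $\Gamma$. By Bertini's theorem on the resolution, $(W,\Gamma)$ is $\epsilon$-lc. Its log discrepancy at $(v,w)$ is at most $A(v,w)$, and $K_W+\Gamma\sim_\Rr0$.

\smallskip\noindent\textit{Step 3: a test valuation.}
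Let $\tilde v$ be the valuation given by $(v,w)=(r\cdot\ord_E,1)$. By the choice of $l$, formula \eqref{eq:A} gives
$$a(\tilde v,W,\Gamma)\le r\cdot a(E,X,B^+)+1=1.$$
We claim that $\tilde v(\mathfrak n)\ge r$. It suffices to consider a nonzero homogeneous element $\psi t^j\in\mathfrak n$. Put $F:=\ddiv(\psi)-jD\ge0$. By Lemma \ref{lem:val}(1),
$$\tilde v(\psi t^j)=r\cdot\mult_EF+j.$$
This is at least $r$ if $j\ge r$. It is also at least $r$ if $j=0$, because then $\psi\in\mathfrak m_z$. Let $0<j<r$. Then $rF$ is the divisor of $\psi^r/\psi_0^j\in\Oo(Z)$. This function vanishes at $z$, for otherwise $jD\sim0$ over a neighborhood of $z$. Hence $\mult_EF>0$. As $\mult_ED\in\Zz$, we get $\mult_EF\ge1$. This proves the claim.

Apply Theorem \ref{thm:bs} to $(W,\Gamma)$, $g$ and $o$. The center of $\tilde v$ on $T$ is $o$, and the resulting divisor $P$ satisfies $\tilde v(g^*P)\ge r$. Therefore
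$$0\le a(\tilde v,W,\Gamma+\tau g^*P)\le1-\tau r.\qedhere$$
\end{proof}

\section{Log discrepancies of lc places}

Throughout this section we fix a real number $a>0$ for which $\bm S(a)$ holds, an integer $d>0$ and a DCC set $\Ii\subset[0,1]$. We write $\mathcal C:=\mathcal C(d,\Ii,a)$.

\subsection{The descending chain condition}

\begin{prop}\label{prop:dcc}
Let $\mathcal D$ be the set of numbers $a(E,X,B)$, where $(X/Z\ni z,B)\in\mathcal C$, the prime divisor $E$ over $X$ passes through $z$, and
\begin{enumerate}
\item either $a(E,X,B)<1$,
\item or $E$ is an lc place of some $\Rr$-complement of $(X/Z\ni z,B)$.
\end{enumerate}
Then $\mathcal D$ satisfies the DCC.
\end{prop}

\begin{proof}
Suppose that $k_i:=a(E_i,X_i,B_i)\in\mathcal D$ is strictly decreasing. Apply Lemma \ref{lem:extract}, with $B_i^+=B_i$ in case (1). By \eqref{eq:BY} we obtain sub-pairs
$$(Y_i,\Delta_i+(1-k_i)E_i),\qquad\Delta_i\in\Ii,$$
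with the same log discrepancies as $(X_i,B_i)$. If $k_i\ge1$, we are in case (2), so $(Y_i,\Delta_i+E_i)$ is lc.

Suppose first that infinitely many $E_i$ are not vertical. For these we are in case (1), by Remark \ref{rem:shrink}. Restricting to general fibers of $Y_i\to Z_i$ gives projective klt pairs of dimension $<d$ with numerically trivial log canonical divisor. Their coefficients lie in a DCC set and include infinitely many of the distinct numbers $1-k_i$. This contradicts the global ACC \cite[Theorem 1.5]{HMX14}, by which such coefficients form a finite set.

So we may assume that $E_i$ is vertical and contains the fiber of $Y_i$ over $z_i$. Then every prime divisor $F$ over $z_i$ has $\mult_FE_i>0$, where $E_i$ is regarded as a $\Qq$-Cartier divisor on $Y_i$. For small $\theta\ge0$ the sub-pair $(Y_i,\Delta_i+(1-k_i+\theta)E_i)$ is klt. Its least log discrepancy over $z_i$ is
$$m_i(\theta)=\min_{F\text{ over }z_i}\big(a(F,X_i,B_i)-\theta\mult_FE_i\big).$$
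This minimum may be taken over the finitely many components of the fiber on a fixed log resolution of the sub-pair and of $\mathfrak m_{z_i}$. Hence $m_i$ is continuous and strictly decreasing, with $m_i(0)=a$. Choose $0<\theta_i<k_i-k_{i+1}$ so small that
$$a-\tfrac1i<m_i(\theta_i)<a.$$
The numbers $k_i':=k_i-\theta_i$ are positive and strictly decreasing. Let $y_i\in E_i$ be the generic point of the center on $Y_i$ of a divisor attaining $m_i(\theta_i)$. Every divisor with center $\bar y_i$ is over $z_i$, so
$$\mld\big(y_i,Y_i,\Delta_i+(1-k_i')E_i\big)=m_i(\theta_i).$$
These numbers tend to $a$ from below.

If $k_i'\le1$ for all large $i$, they are mlds of klt pairs with coefficients in the DCC set $\Ii\cup\{1-k_i'\}_{i\gg0}$. This contradicts $\bm M(a)$. Otherwise $k_i'>1$ for all $i$ and each $(Y_i,\Delta_i+E_i)$ is lc. This contradicts $\bm S(a)$ for the ACC set $\{k_i'-1\}_i$.
\end{proof}

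\begin{cor}\label{cor:finite}
There are a finite set $\Ii_1\subset\Ii$ and a real number $\epsilon>0$ such that, for every $(X/Z\ni z,B)\in\mathcal C$, after shrinking $Z$ we have $B\in\Ii_1$ and $(X,B)$ is $\epsilon$-lc.
\end{cor}

\begin{proof}
If $b>0$ is the coefficient of a component of $B$ passing through $z$, then $1-b\in\mathcal D$. These coefficients satisfy both chain conditions, so they form a finite set. The DCC set $\mathcal D\cup\{1\}$ consists of positive numbers. Let $\epsilon$ be its minimum, and use Remark \ref{rem:shrink}(2).
\end{proof}

\subsection{The ascending chain condition}

For each germ in $\mathcal C$, fix an $\Rr$-complement $B^+$ as in Lemma \ref{lem:comp}. Shrink $Z$ as in Corollary \ref{cor:finite} and Remark \ref{rem:shrink}(2).

\begin{defn}
Let $D$ be a $\Qq$-Cartier Weil divisor on $X$ such that $\mult_ED\notin\Zz$ for some lc place $E$ of $(X,B^+)$. We set
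$$\ell(D):=\min\{a(E,X,B)\mid E\text{ is an lc place of }(X,B^+),\ \mult_ED\notin\Zz\}.$$
The minimum exists by Proposition \ref{prop:dcc}. Let $\mathcal L\subset\mathcal D$ be the set of all numbers $\ell(D)$, as both the germ and $D$ vary.
\end{defn}

\begin{prop}\label{prop:finite}
The set $\mathcal L$ is finite.
\end{prop}

\begin{proof}
By Proposition \ref{prop:dcc} it suffices to prove the ACC. Let $c:=\min\{\gamma,a/2\}$, with $\gamma$ as in Lemma \ref{lem:comp}. Given $\ell=\ell(D)$, let $x\in X$ be the generic point of the center of an lc place attaining it. Put
$$\eta:=\frac{c}{1+\ell},\qquad B_\eta:=B^+-\eta(B^+-B).$$
Then $(X,B_\eta)$ is klt. For a valuation $v$ with center $\bar x$, consider
$$\Phi(v):=a(v,X,B_\eta)+c\fr{v(D)}+c\fr{-v(D)}.$$
By \eqref{eq:saw} there are three cases.
\begin{itemize}
\item If $v(D)\in\Zz$, then $\Phi(v)\ge2c$.
\item If $a(v,X,B^+)>0$, then $\Phi(v)\ge\gamma+c\ge2c$.
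\item Otherwise $v$ is a multiple of an lc place $E$ with $\mult_ED\notin\Zz$, and
$\Phi(v)=\eta\cdot a(v,X,B)+c\ge\eta\ell+c$.
\end{itemize}
Equality occurs in the last case, and $\eta\ell<c$. Therefore
\begin{equation}\label{eq:Phi}
\min_v\Phi(v)=c+\frac{c\,\ell}{1+\ell}<2c\le a.
\end{equation}

Now suppose that $\ell_i\in\mathcal L$ is strictly increasing. The corresponding numbers $\eta_i$ decrease. The coefficients of the boundaries $B_{\eta_i}$ have the form $b^+-\eta_i(b^+-b)$, where $b^+\ge b$ lie in the finite sets $\Ii^+$ and $\Ii_1\cup\{0\}$. So they form a DCC set. On the other hand, the numbers \eqref{eq:Phi} strictly increase. This contradicts Proposition \ref{prop:twisted}, applied to the divisors $D_i$ and $-D_i$.
\end{proof}

\section{Proof of the main theorems}

\begin{thm}\label{thm:general}
Let $a>0$ be any real number for which $\bm S(a)$ holds. Then the conclusion of Theorem \ref{thm:forward} holds for $a$, for every $d$ and every DCC set $\Ii\subset[0,1]$.
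\end{thm}

\begin{proof}
We keep the notation of Section 5. Let $\Lambda\subset\Rr$ be the group generated by $1$ and the finite set $\Ii_1$. Choose a $\Zz$-basis $\lambda_1,\dots,\lambda_s$ of $\Lambda$; it is linearly independent over $\Qq$. By Proposition \ref{prop:finite} there is an integer $m>0$ such that
\begin{equation}\label{eq:m}
m\cdot(\mathcal L\cap\Qq\Lambda)\subset\Lambda.
\end{equation}

Let $(X/Z\ni z,B)\in\mathcal C$. Write
$$K_X+B=\sum_{j=1}^s\lambda_jD_j$$
with Weil divisors $D_j$. The left side is a real combination of principal divisors. Apply to its coefficients a $\Qq$-linear map $\Rr\to\Qq$ sending $\lambda_j$ to $1$ and the other basis elements to $0$. This shows that $D_j\sim_\Qq0$.

For a prime divisor $E$ on a resolution $X'\to X$ we have
$$a(E,X,B)=1+\mult_EK_{X'}-\sum_j\lambda_j\mult_ED_j.$$
As $1\in\Lambda$, it follows that $a(E,X,B)\in\Qq\Lambda$, and that
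\begin{equation}\label{eq:iff}
m\cdot a(E,X,B)\in\Lambda\iff\mult_E(mD_j)\in\Zz\text{ for all }j.
\end{equation}

We claim that each $mD_j$ has integral multiplicity along every lc place of $(X,B^+)$. If not, $\ell(mD_j)$ is defined and is attained by an lc place $E$ with $\mult_E(mD_j)\notin\Zz$. Then $a(E,X,B)\in\mathcal L\cap\Qq\Lambda$, and \eqref{eq:m} contradicts \eqref{eq:iff}.

By the claim, Lemma \ref{lem:comp} and Corollary \ref{cor:finite}, Theorem \ref{thm:places} applies to each $mD_j$, with $r_0=r_0(d,\min\{\epsilon,\gamma\})$. So $P_j:=r_0!\,mD_j$ is principal over a neighborhood of $z$, and we take $\mu_j:=\lambda_j/(r_0!\,m)$. If $\Ii\subset\Qq$, then $\Lambda=\frac1q\Zz$ for some integer $q>0$, and we take $\lambda_1=1/q$ and $I=r_0!\,mq$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:forward}]
Combine Theorems \ref{thm:sub} and \ref{thm:general}.
\end{proof}

\begin{rem}\label{rem:above1}
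The assumption $a\le1$ enters the proof of Theorem \ref{thm:forward} only through Theorem \ref{thm:sub}. A Seifert bundle sees $v(S)$ only modulo $\Zz$, and above $1$ this loses information. For example, let $S=(x_1^2+\dots+x_n^2=0)\subset\Aa^n$ with $n\ge3$. Then $\mld(0,\Aa^n,-kS)=n+2k$, whereas $\min_v\big(a(v,\Aa^n,0)+k\fr{v(S)}\big)=n+k$. We do not know whether $\bm M(a)$ implies $\bm S(a)$ for $a>1$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Statements (1) and (2) are $\bm M(a)$ and $\bm L(a)$. The implication (1)$\Rightarrow$(3) is the case $X=Z$ of Theorem \ref{thm:forward}.

The implication (1)$\Rightarrow$(2) is the argument of \cite{BS10} (see also \cite[Theorem 1.8]{Liu18}), which we recall. Suppose that $t_i$ is a strictly increasing sequence of $a$-lc thresholds. By the ACC for lc thresholds \cite[Theorem 1.1]{HMX14}, we may assume that $t_i$ is less than the corresponding lc threshold. By continuity, $\mld(x_i,X_i,B_i+t_iG_i)=a$. For $t_i'\in(t_i,t_{i+1})$ close to $t_i$ we then have
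$$a-\tfrac1i<\mld(x_i,X_i,B_i+t_i'G_i)<a.$$
The coefficients of these pairs satisfy the DCC, contradicting (1).

It remains to show that if (1) fails, then so do (2) and (3). Let $a_i:=\mld(x_i,X_i,B_i)>0$ strictly increase to $a$, with $\dim X_i=d$ and $B_i$ in a DCC set. Let $H_i:=X_i\times\{0\}\subset X_i\times\Aa^1$. Lemma \ref{lem:mld} with $D_1=0$ gives, for $0\le t\le1$,
\begin{equation}\label{eq:prod}
\mld\big((x_i,0),X_i\times\Aa^1,B_i\times\Aa^1+tH_i\big)=a_i+1-t.
\end{equation}
So the $a$-lc threshold of $H_i$ is $a_i+1-a$. These numbers strictly increase, and (2) fails.

For (3), pass to a $\Qq$-factorial dlt modification, and replace $x_i$ by the generic point of the center of a divisor computing $a_i$. This preserves $a_i$ and adds at most $1$ to the set of coefficients. We may assume that all components of $B_i$ contain $x_i$. The sum of their coefficients is at most $d$ by \cite[Theorem 18.22]{Kol92}, so their number is bounded. After passing to a subsequence, this number is constant and each coefficient forms a non-decreasing sequence.

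Replace each coefficient of $B_i$ by a strictly smaller positive rational number. We choose it within $1/i$ of the old one, and so close that the mld stays below $a$. The new pairs are klt. Their coefficients form finitely many sequences, each converging from below, and hence satisfy the DCC. Their mlds, still denoted $a_i$, are rational and tend to $a$ from below. After cutting by general hyperplanes and passing to a subsequence, the points $x_i$ are closed and the dimension is constant.

Now take $t_i:=1-(a-a_i)$ in \eqref{eq:prod}. We obtain klt pairs whose mld at a closed point is exactly $a$ and whose coefficients lie in a DCC set of rational numbers. Since $t_i<1$ tends to $1$, the denominators of $t_i$ are unbounded. So the indices are unbounded, and (3) fails.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By Proposition \ref{prop:twisted}, statement (1) is equivalent to $\bm M(1)$, and it implies $\bm M(a)$ for every $0<a\le1$. Now apply Theorem \ref{thm:main}.
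\end{proof}

\end{document}
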